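# On the uniform boundedness of Brauer groups in fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal X\to U$ be a smooth projective fibration over a number field. We bound the set of rational points whose fiber has a large Brauer group, treating all primes at once and without assuming the Tate conjecture. In a Lefschetz pencil of surfaces with a nonzero vanishing 2-form, uniform boundedness holds outside $O(B^\varepsilon)$ fibers of height at most $B$. For surfaces of degree at least 4 in $\mathbb P^3$, all but $O(B^\varepsilon)$ members of the pencil have trivial Brauer group. Over a base of any dimension, we confine the exceptions to a hypersurface of degree $O(B^\varepsilon)$, up to a number of cyclic factors determined by the monodromy.

## 1. Introduction

Let $K$ be a number field with absolute Galois group $G_K$, and let $X$ be a smooth projective variety over $K$. Write $\mathrm{Br}(X)=H^2_{\mathrm{et}}(X,\mathbb G_m)$ and $\bar X=X_{\bar K}$.

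Skorobogatov and Zarhin [SZ] asked whether $\mathrm{Br}(\bar X)^{G_K}$ is finite. The finiteness of its $\ell$-primary part is equivalent to the Tate conjecture for divisors. Qin [Qin] related this group to Tate–Shafarevich groups, and reduced the question over finitely generated fields of characteristic 0 to the case of $\mathbb Q$. For K3 surfaces and abelian varieties, the group is conjectured to be bounded in families (cf. [VA], [OSZ]).

For general fibers, much less is available. Harari's specialization theorem [Har] requires a finite geometric Brauer group. Cadoret and Charles [CC], building on [CT], proved uniform boundedness in one-parameter families, but for one prime at a time and under the Tate conjecture (see also [CP]). The sieve arguments that treat all primes at once, such as [CGJ] and [Zyw], first limit the relevant primes by the Masser–Wüstholz estimates. Those estimates are specific to abelian varieties.

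Here we give a substitute for these estimates that is valid outside a very small set of fibers. We deduce uniform boundedness at all primes, with $O(B^\varepsilon)$ exceptions.

### 1.1. Main results

Let $H$ be the multiplicative height on $\mathbb P^N(K)$ relative to $K$. Thus $\mathbb P^1(K)$ has about $B^2$ points of height at most $B$. Throughout, $B\ge 3$.

**Theorem 1.1.** *Let $Y$ be a smooth projective geometrically connected threefold over $K$. Let $(X_t)_{t\in\mathbb P^1}$ be a Lefschetz pencil of hyperplane sections, defined over $K$, whose smooth members satisfy $h^{2,0}(X_t)>h^{2,0}(Y)$. For every $\varepsilon>0$ there is a constant $C$ with the following property. For all but at most $CB^\varepsilon$ points $t\in\mathbb P^1(K)$ with $H(t)\le B$, the surface $X_t$ is smooth and*
$$\mathrm{Br}(Y)\longrightarrow \mathrm{Br}(X_t)$$
*is injective with cokernel of order at most $C$.*

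Now let $U\subseteq\mathbb P^N_K$ be a smooth, geometrically connected, locally closed subvariety of dimension $n\ge1$. Let $\mathcal X\to U$ be any smooth projective morphism, with fibers $X_t$. Fix an embedding $\bar K\subset\mathbb C$ and a base point $o\in U(\mathbb C)$, and put
$$\Lambda=H^2(X_o,\mathbb Z(1))/\mathrm{torsion}.$$
Let $\Gamma\subset \mathrm{GL}(\Lambda)$ be the topological monodromy group, and let $G$ be the identity component of its Zariski closure. The group $G$ is semisimple [De1, 4.2.9]. We call $V=\Lambda/\Lambda^G$ the *variable part*.

The maximal divisible subgroup of $\mathrm{Br}(\bar X_t)$ is a quotient of $\Lambda\otimes\mathbb Q/\mathbb Z$, and its index is finite and independent of $t$. Let $\mathrm{Br}^{\mathrm{var}}(\bar X_t)$ be the quotient of this subgroup by the image of $\Lambda^G\otimes\mathbb Q/\mathbb Z$. That image is zero if $\Lambda^G$ consists of divisor classes.

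Choose a closed $\mathbb Q$-subgroup $\mathbf N\subseteq\mathrm{GL}(V_{\mathbb Q})$ containing $G$ as a normal subgroup, such that $\pi_1(U)$ acts on $V\otimes\mathbb Q_\ell$ through $\mathbf N(\mathbb Q_\ell)$ for every $\ell$. The normalizer of $G$ is always a valid choice. Fix $D\ge1$, put $e=D!$, and define
$$z=\max_{\sigma\in \mathbf N(\bar{\mathbb Q})}\ \min_{g\in G(\bar{\mathbb Q})}\ \big(\text{algebraic multiplicity of the eigenvalue }1\text{ of }(\sigma g)^e\big).$$

For a real number $R$, let $\mathcal E(B,R)$ be the set of $t\in U(K)$ with $H(t)\le B$ such that $\mathrm{Br}^{\mathrm{var}}(\bar X_t)^{G_L}$ contains $(\mathbb Z/r)^{z+1}$ for some integer $r>R$ and some extension $L/K$ of degree at most $D$.

**Theorem 1.2.** *With these notations, the following statements hold.*

1. *There is a constant $A$ such that $\mathcal E(B,A(\log B)^A)$ lies on a hypersurface of degree at most $A(\log B)^A$ that does not contain $U$.*
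2. *For every $\varepsilon>0$ there is a constant $C$ such that $\mathcal E(B,C)$ lies on a hypersurface of degree at most $CB^\varepsilon$ that does not contain $U$.*

Suppose that $\mathbf N$ acts on $G$ by inner automorphisms and that $V$ has no zero weight, as when $\mathbf N=G=\mathrm{SO}(V)$ with $V$ of even rank. Then $z=0$. In this case the groups $\mathrm{Br}^{\mathrm{var}}(\bar X_t)^{G_L}$ are finite and uniformly bounded outside the hypersurface in (2). If $G=\mathrm{SO}(V)$, $\mathbf N=\mathrm O(V)$ and $D=1$, then $z=1$.

**Remark 1.3.** These results fall short of the conjectures in two ways.

(i) We do not show that the exceptional sets are finite, or that they are not Zariski dense. Nor do we prove the Tate conjecture for any prescribed fiber.

(ii) In general we cannot remove the $z$ cyclic factors. For example, every element of an odd special orthogonal group fixes a vector, so no single Frobenius element can exclude an invariant class. Theorem 1.1 does remove the cyclic factor for Lefschetz pencils, in both parities.

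### 1.2. Applications

**Corollary 1.4.** *Let $(X_t)$ be a Lefschetz pencil of surfaces of degree $d\ge4$ in $\mathbb P^3_K$, and let $\varepsilon>0$. For all but $O(B^\varepsilon)$ points $t\in\mathbb P^1(K)$ of height at most $B$, the map $\mathrm{Br}(K)\to\mathrm{Br}(X_t)$ is an isomorphism and $\mathrm{Br}(\bar X_t)^{G_K}$ is finite.*

Artin asked whether proper schemes over $\mathbb Z$ have finite Brauer groups.

**Corollary 1.5.** *Let $t$ be a non-exceptional point in Corollary 1.4.*

1. *Every regular proper flat model of $X_t$ over $\mathcal O_K$ has finite Brauer group.*
2. *Let a smooth surface birational to $X_t$ be fibered over a curve as in [Qin, Thm. 1.1]. Then the $G_K$-invariant part of the geometric Tate–Shafarevich group of the Jacobian of the generic fiber is finite.*

### 1.3. Sketch of the proof

An invariant class of order $r$ forces every Frobenius polynomial of $X_t$ to vanish at 1 modulo $r$. If $r$ is much larger than $N\mathfrak p$, this congruence is an equality. Then $t$ lies in a proportion $N\mathfrak p^{-\delta}$ of the residue classes modulo $\mathfrak p$. Very few points can satisfy this at all small primes, so $r$ is small for the remaining points. This step replaces the Masser–Wüstholz estimates. A second sieve, using large primes, treats each remaining value of $r$.

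For a Lefschetz pencil, only half of the primes are useful, and this half is cut out by a quadratic character depending on $t$. We show that few characters are biased on small primes, and that each character arises from few $t$.

The sieves themselves are known. Lemma 2.5 is a form of the determinant method ([HB], [Sal]; compare [Wal]). Lemma 2.6 is a weighted form of Gallagher's larger sieve [Gal], and Lemma 2.7 is Linnik's argument [Lin]. The use of the larger sieve with Frobenius conditions in families is due to Ellenberg–Elsholtz–Hall–Kowalski [EEHK] and Zywina [Zyw].

### Notations

The letter $A$ denotes a positive constant that depends only on the fixed data and may change from line to line. It never depends on $B$, $r$, $\mathfrak p$, $\varepsilon$ or $\eta$. For a prime $\mathfrak p$ of $K$, we write $q=N\mathfrak p$ and let $p$ be the residue characteristic. Let $\mathcal P(x)$ be the set of primes of degree one with $x<q\le2x$. For large $x$, we have $|\mathcal P(x)|\asymp x/\log x$.

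## 2. Preliminary results

Until §3.3 we allow $\Lambda=H^{2m}(X_o,\mathbb Z(m))/\mathrm{torsion}$ for any $m\ge1$, with $\Gamma,G,V,\mathbf N,z$ defined as above. Let $b$ be the rank of $\Lambda$, and let $\Gamma_r$ be the image of $\Gamma$ in $\mathrm{GL}(\Lambda/r)$. We may assume that $V\ne0$.

### 2.1. Special points

The geometric monodromy group is normal in the arithmetic one. Hence $V\otimes\widehat{\mathbb Z}$ is an étale local system on $U$. Let $V_t$ be its stalk at $t\in U(K)$. We call $t$ *$r$-special* if
$$(T-1)^{z+1}\ \text{ divides }\ \det(T-\sigma^e\mid V_t/r)\ \text{ in }(\mathbb Z/r)[T]\quad\text{for all }\sigma\in G_K.$$
We call $t$ *weakly $r$-special* if the same holds with $T-1$ in place of $(T-1)^{z+1}$. Both properties pass to divisors of $r$.

**Lemma 2.1.** *Let $W$ be a $G_K$-module, free of finite rank over $\widehat{\mathbb Z}$, whose rational $\ell$-adic representation is a quotient of that of $V_t$ for every $\ell$. Let $[L:K]\le D$. If $(W\otimes\mathbb Q/\mathbb Z)^{G_L}$ contains $(\mathbb Z/r)^{z+1}$, then $t$ is $r$-special. If it contains $\mathbb Z/r$, then $t$ is weakly $r$-special.*

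*Proof.* We have $\sigma^e\in G_L$ for every $\sigma\in G_K$. A free $\mathbb Z/r$-submodule of $W/r$ is a direct summand. If $\sigma^e$ acts trivially on such a submodule of rank $j$, then $(T-1)^j$ divides its characteristic polynomial on $W/r$. That polynomial divides the one on $V_t/r$. ∎

For $m=1$, the lemma applies to $\mathrm{Br}^{\mathrm{var}}(\bar X_t)=W\otimes\mathbb Q/\mathbb Z$. Here $W$ is the profinite completion of the torsion-free quotient of $\Lambda/(\Lambda^G+\mathrm{NS}(\bar X_t))$.

### 2.2. Reduction modulo primes

We may shrink $U$, since this does not change $\Gamma$ and the discarded points lie on a fixed hypersurface. Spread the fibration out over $\mathcal O=\mathcal O_K[1/M]$, with base $\mathcal U$ open in its closure $\bar{\mathcal U}\subseteq\mathbb P^N_{\mathcal O}$. We enlarge $M$ as needed, and consider only primes $\mathfrak p\nmid M$.

**Lemma 2.2.** *After shrinking $\mathcal U$, there is a morphism $f:\mathcal U\to\mathcal T$, with $\mathcal T$ open in $\mathbb A^{n-1}_{\mathcal O}$, such that:*

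(a) *$f$ is the complement of a finite étale divisor in a smooth projective family of geometrically connected curves;*

(b) *for $y\in\mathcal T(\mathbb F_{\mathfrak p})$ and $p\nmid r$, the restriction of $\Lambda/r$ to $f^{-1}(y)$ is tame and has geometric monodromy group $\Gamma_r$.*

*Proof.* The fundamental group of a general linear curve section surjects onto that of $U(\mathbb C)$ [GM, II.5.1]. Take a general linear projection to $\mathbb P^{n-1}$, and shrink its source and target so that (a) holds. The fibration is topologically locally trivial, so all its complex fibers have monodromy group $\Gamma$.

Lift $y$ to a point of $\mathcal T$ over the local ring at $\mathfrak p$. By Abhyankar's lemma, every finite étale cover of the resulting relative curve is tame, and its normalized compactification is smooth over the local ring [SGA1, XIII]. Hence its two geometric fibers have the same number of connected components. This gives (b). ∎

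For $x\in\mathcal U(\mathbb F_{\mathfrak p})$, let $F_x$ be the geometric Frobenius at $x$.

**Lemma 2.3.** *The polynomial $P_x=\det(T-F_x\mid V\otimes\mathbb Z_\ell)$ lies in $\mathbb Z[1/p][T]$ and is independent of $\ell\neq p$. Its roots have absolute value 1, and $q^{mb}P_x\in\mathbb Z[T]$.*

*Proof.* By Deligne, the characteristic polynomial on $\Lambda$ is rational and independent of $\ell$. Its roots have absolute value 1 and become integral after multiplication by $q^m$. It therefore suffices to prove rationality and independence of $\ell$ for $\Lambda^G$.

Choose $r_0$ such that the kernel of $\Gamma\to\Gamma_{r_0}$ lies in $G$, and assume $r_0\mid M$. Let $Z$ be the fiber of $f$ through $x$. The cover $\mathrm{Isom}((\Lambda/r_0)_x,\Lambda/r_0)$ of $Z$ has a canonical rational point over $x$. Let $Z'$ be its component through this point. Then $Z'$ is geometrically connected, and by Lemma 2.2 its geometric monodromy is Zariski dense in $G$. Since $G$ is semisimple,
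$$H^2_c(\bar Z',\Lambda\otimes\mathbb Q_\ell)\cong\Lambda^G\otimes\mathbb Q_\ell(-1),$$
with Frobenius acting as $qF_x$.

The $L$-function of $\Lambda\otimes\mathbb Q_\ell$ on $Z'$ lies in $\mathbb Q(T)$ and is independent of $\ell$. By [De2, 3.3.1], the eigenvalues on $H^2_c$ are exactly its inverse poles of weight 2. The claim follows. ∎

### 2.3. Exceptional residue classes

Let $\mathbf C\subseteq\mathrm{GL}(V)$ be a closed subscheme defined by finitely many integer polynomials in the coefficients of the characteristic polynomial. Assume that
$$\mathbf C\text{ contains no coset }\sigma G\text{ with }\sigma\in\mathbf N(\bar{\mathbb Q}).\tag{2.1}$$
For $p\nmid r$, let $\Omega_{\mathfrak p}(r)$ be the set of $x\in\bar{\mathcal U}(\mathbb F_{\mathfrak p})$ such that either $x\notin\mathcal U$ or $F_x\in\mathbf C(\mathbb Z/r)$. Let $\Omega_{\mathfrak p}$ be the intersection of these sets over all $r$ prime to $p$.

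**Proposition 2.4.** *Put $\delta=1/(2b^2)$.*

(a) *There are numbers $0<\rho(r)\le1$, indexed by prime powers and tending to 0 as $r\to\infty$, such that $|\Omega_{\mathfrak p}(r)|\le A\rho(r)q^n$ whenever $p\nmid r$ and $q\ge r^{2b^2}$.*

(b) *We have $|\Omega_{\mathfrak p}|\le Aq^{n-\delta}$.*

(c) *If $r$ is prime to $p$ and $r>q^A$, then $\Omega_{\mathfrak p}(r)=\Omega_{\mathfrak p}$.*

*Proof.* Extend $\mathbf N$ over $\mathbb Z$ by Zariski closure. Let $\bar\Gamma$ be the closure of the image of $\Gamma$ in $\mathrm{GL}(V\otimes\mathbb Z_\ell)$, with Haar probability measure $\mu$. For $r=\ell^k$, put
$$\rho_0(r)=\max_{\sigma\in\mathbf N(\mathbb Z_\ell)}\mu\{\gamma\in\bar\Gamma:\ \sigma\gamma\bmod r\in\mathbf C(\mathbb Z/r)\},\qquad \rho(r)=\max(\rho_0(r),1/r).$$

First fix $\ell$. As $G$ is semisimple, $\bar\Gamma$ contains an open subgroup of $G(\mathbb Q_\ell)$ with finite index. By (2.1), the scheme $\mathbf C$ meets each coset of $G$ in $\mathbf N$ in a proper closed subset, and this remains true over $\mathbb Q_\ell$. So for each $\sigma$, the measures above decrease to 0 as $k\to\infty$. They are continuous in $\sigma$, and $\mathbf N(\mathbb Z_\ell)$ is compact. Dini's theorem gives $\rho_0(\ell^k)\to0$.

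Next let $\ell$ be large, and let $\tilde G$ be the simply connected cover of $G$. By Nori [Nor, Thm. 5.1], the reduction of $\bar\Gamma$ contains the image of $\tilde G(\mathbb F_\ell)$. Consider the projection
$$\{(\tau,g)\in\mathbf N\times\tilde G:\ \tau g\in\mathbf C\}\longrightarrow\mathbf N.$$
Its fibers have dimension less than $\dim G$ in characteristic 0, hence in all large characteristics. They form a family of finite type, so each has at most $A\ell^{\dim G-1}$ points over $\mathbb F_\ell$. Since $|\tilde G(\mathbb F_\ell)|\ge(\ell-1)^{\dim G}$, we obtain
$$\rho(\ell^k)\le\rho(\ell)\le A/\ell.\tag{2.2}$$
Together, the two estimates show that $\rho(r)\to0$.

Let $Z$ be a fiber of $f$ over $\mathcal T(\mathbb F_{\mathfrak p})$. The Frobenius elements of its rational points lie in a single coset of $\Gamma_r$. For each $\tau$ in this coset, twisting the geometric $\Gamma_r$-cover gives a geometrically connected cover $Z_\tau\to Z$. The number of its rational points above $x$ equals the number of $\gamma\in\Gamma_r$ with $\gamma F_x\gamma^{-1}=\tau$.

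By tameness, $Z_\tau$ has genus at most $A|\Gamma_r|\le Ar^{b^2}\le A\sqrt q$. The Weil bound gives $|Z_\tau(\mathbb F_{\mathfrak p})|\le Aq$. Summing over the $\tau$ that act on $V/r$ by an element of $\mathbf C$, we get
$$|\Gamma_r|\cdot|Z(\mathbb F_{\mathfrak p})\cap\Omega_{\mathfrak p}(r)|\le\rho_0(r)\,|\Gamma_r|\cdot Aq.$$
There are at most $q^{n-1}$ such fibers. The boundary contributes at most $Aq^{n-1}\le Aq^n/r$ points. This proves (a).

For (b), we may assume that $q$ is large. Choose a prime $\ell\ne p$ between $q^\delta/4$ and $q^\delta$, and apply (a) and (2.2).

For (c), let $x\notin\Omega_{\mathfrak p}$. Some defining polynomial of $\mathbf C$ then takes a nonzero value at $P_x$. By Lemma 2.3, this value lies in $\mathbb Z[1/p]$ and its numerator has size at most $q^A$. If $x\in\Omega_{\mathfrak p}(r)$, then $r$ divides this numerator. ∎

### 2.4. Sieve lemmas

**Lemma 2.5.** *There is a constant $A$ with the following property. Let $S\subseteq U(K)$ consist of points of height at most $B$. Suppose that $S$ occupies at most $\nu_{\mathfrak p}$ classes in $\bar{\mathcal U}(\mathbb F_{\mathfrak p})$ for each $\mathfrak p$ in a finite set $\mathcal P$. Let $k\ge1$ be an integer such that*
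$$\nu_{\mathfrak p}\le(k/4n)^n\ \text{ for all }\mathfrak p\in\mathcal P,\qquad\sum_{\mathfrak p\in\mathcal P}\nu_{\mathfrak p}^{-1/n}\log q\ge A\log B.$$
*Then $S$ lies on a hypersurface of degree $k$ that does not contain $U$.*

*Proof.* Choose a finite linear projection $\bar{\mathcal U}\to\mathbb P^n_{\mathcal O}$, enlarging $M$ if necessary. It increases heights by at most a bounded factor. So we may assume that $S\subseteq\mathbb P^n(K)$.

Put $R=\binom{k+n}{n}$. If no nonzero form of degree $k$ vanishes on $S$, there are points $t_1,\dots,t_R\in S$ at which the monomials of degree $k$ have nonzero determinant $\Delta$. For each place $w$, put
$$\Delta_w=|\Delta|_w\prod_i\|t_i\|_w^{-k}.$$
This does not depend on the homogeneous coordinates of the $t_i$. The product formula gives $\prod_w\Delta_w\ge B^{-kR}$. We have $\Delta_w\le1$ at finite places. The infinite places together contribute at most $R!^{[K:\mathbb Q]}\le \exp(AkR)$.

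Suppose that $u$ of the points are congruent modulo $\mathfrak p$. Dehomogenize by a common unit coordinate, and expand each monomial at one of these points. By the Cauchy–Binet formula, every maximal minor of the corresponding $u$ rows has valuation at least $d_1+\dots+d_u$, where $d_1\le d_2\le\cdots$ are the degrees of the monomials in $n$ variables. Since $d_j\ge j^{1/n}-1$, this sum is at least $\frac12u^{1+1/n}-u$.

Laplace expansion, convexity and the bound $R\ge(k/n)^n$ now give
$$-\log\Delta_{\mathfrak p}\ge R\Big(\tfrac12(R/\nu_{\mathfrak p})^{1/n}-1\Big)\log q\ge\frac{kR}{4n}\,\nu_{\mathfrak p}^{-1/n}\log q.$$
Summing over $\mathcal P$ contradicts the product formula if $A$ is large enough. ∎

The next lemma lets the useful primes depend on the point.

**Lemma 2.6.** *Let $S\subseteq\mathbb P^1(K)$ consist of points of height at most $B$. For $\mathfrak p$ in a finite set $\mathcal P$, let $\Sigma_{\mathfrak p}\subseteq\mathbb P^1(\mathbb F_{\mathfrak p})$ have at most $\nu_{\mathfrak p}$ elements. Put $w_{\mathfrak p}=\nu_{\mathfrak p}^{-1}\log q$ and $w=\sum_{\mathcal P}w_{\mathfrak p}$. Suppose that, for every $t\in S$, the primes at which $t$ reduces into $\Sigma_{\mathfrak p}$ have total weight at least $w/3$. If $w\ge A\log B$ for a suitable constant $A$, then*
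$$|S|\le\sum_{\mathfrak p\in\mathcal P}\log q.$$

*Proof.* Let $s_{\mathfrak p}$ be the number of points of $S$ that reduce into $\Sigma_{\mathfrak p}$. At least $s_{\mathfrak p}^2/\nu_{\mathfrak p}-s_{\mathfrak p}$ ordered pairs of distinct points are congruent modulo $\mathfrak p$. For a given pair, the sum of $\log q$ over its primes of congruence is at most $h=2\log B+[K:\mathbb Q]\log2$. Hence
$$\sum w_{\mathfrak p}s_{\mathfrak p}^2\le h|S|^2+|S|\sum\log q.$$
By hypothesis, $\sum w_{\mathfrak p}s_{\mathfrak p}\ge w|S|/3$. By Cauchy–Schwarz, the left side above is at least $w|S|^2/9$. It suffices to choose $A$ so that $w/9\ge h+1$. ∎

**Lemma 2.7.** *Fix $a\ge1$ and $0<\eta<1$. There is a constant $c=c(K,a,\eta)$ such that all but $c(\log B)^c$ Hecke characters $\chi$ of $K$, of order at most 2 and with conductor of norm at most $B^a$, satisfy*
$$\Big|\sum_{\mathfrak p\in\mathcal P(x)}\chi(\mathfrak p)\Big|\le\frac14|\mathcal P(x)|\quad\text{for every power of two }x\in[B^\eta,B].\tag{2.3}$$

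*Proof.* We may assume that $B$ is large. Put $Q=B^a$ and $n_K=[K:\mathbb Q]$. There are $O(Q^2)$ characters to consider. For $\chi\ne\chi'$, Landau's generalization of the Pólya–Vinogradov inequality [Lan] gives
$$\sum_{N\mathfrak a\le X}\chi(\mathfrak a)\chi'(\mathfrak a)\ll Q^2X^{1-1/n_K}.$$
If $X\ge Q^{4n_K}$, the rows of the Gram matrix of these characters therefore have absolute sums $O(X)$. By duality,
$$\sum_\chi\Big|\sum_{N\mathfrak a\le X}c_{\mathfrak a}\chi(\mathfrak a)\Big|^2\ll X\sum_{\mathfrak a}|c_{\mathfrak a}|^2.$$

Take $k=\lceil4an_K/\eta\rceil$ and $X=(2x)^k$, and apply this to the $k$-th power of the sum in (2.3). Its coefficients satisfy $\sum|c_{\mathfrak a}|^2\le k!\,|\mathcal P(x)|^k$. So the number of characters that violate (2.3) at $x$ is
$$O_k\big((x/|\mathcal P(x)|)^k\big)=O_k\big((\log B)^k\big).$$
There are $O(\log B)$ values of $x$. ∎

## 3. Proof of the main theorems

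### 3.1. Proof of Theorem 1.2

By Lemma 2.1, it suffices to prove the following statement, which holds in every even cohomological degree.

**Theorem 3.1.** *The conclusions of Theorem 1.2 hold with $\mathcal E(B,R)$ replaced by the set of $t\in U(K)$ of height at most $B$ that are $r$-special for some $r>R$.*

*Proof.* Define $\mathbf C$ by the condition that $(T-1)^{z+1}$ divides $\det(T-h^e)$. It satisfies (2.1) by the definition of $z$. An $r$-special point reduces into $\Omega_{\mathfrak p}(r')$, where $r'$ is the prime-to-$p$ part of $r$.

(1) For $i=1,2$, let $S_i$ be the set of points of height at most $B$ that reduce into $\Omega_{\mathfrak p}$ for all $\mathfrak p\in\mathcal P(ix)$. By Proposition 2.4(b), we may take $\nu_{\mathfrak p}=Ax^{n-\delta}$, and then
$$\sum_{\mathfrak p\in\mathcal P(ix)}\nu_{\mathfrak p}^{-1/n}\log q\gg x^{\delta/n}.$$
Choose $x=A(\log B)^{n/\delta}$ with $A$ large. By Lemma 2.5, each $S_i$ lies on a hypersurface of degree at most $Ax$ that does not contain $U$.

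Let $t$ be an $r$-special point of height at most $B$ outside $S_1\cup S_2$. It avoids $\Omega_{\mathfrak p}$ at two primes of norm at most $4x$ with different residue characteristics. Applying Proposition 2.4(c) at both gives $r\le(4x)^{A}$. This proves (1).

(2) Fix a prime power $r$, and put $y=Mr^{2b^2}$. Let $\mathcal P$ be the set of primes of degree one with $y<q\le x$. For the set of $r$-special points, Proposition 2.4(a) allows $\nu_{\mathfrak p}=A\rho(r)q^n$. By Mertens' estimate,
$$\sum_{\mathfrak p\in\mathcal P}\nu_{\mathfrak p}^{-1/n}\log q=(A\rho(r))^{-1/n}\big(\log(x/y)+O(1)\big).$$
So Lemma 2.5 applies with $x=AyB^{A\rho(r)^{1/n}}$. The $r$-special points of height at most $B$ therefore lie on a hypersurface, not containing $U$, of degree at most
$$Ar^{2b^2}B^{A\rho(r)^{1/n}}.$$

Choose $C_0$ so that the exponent of $B$ is at most $\varepsilon/2$ for all prime powers $r>C_0$. Take the union of these hypersurfaces for $C_0<r\le A(\log B)^A$, together with the hypersurface from (1). Its degree is $O(B^\varepsilon)$. If a point of height at most $B$ outside this union is $r$-special, then every prime power dividing $r$ is at most $C_0$. Hence $r$ is bounded. ∎

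### 3.2. Pencils with orthogonal monodromy

Suppose that $U$ is open in $\mathbb P^1$, that $G=\mathrm{SO}(V)$ and that $\mathbf N=\mathrm O(V)$. Let $v\ge3$ be the rank of $V$. The determinant is a quadratic character of $\pi_1(U)$. It is independent of $\ell$, by Lemma 2.3 and Chebotarev's theorem. Let $\mathcal C\to\mathbb P^1$ be the associated double cover.

**Theorem 3.2.** *Assume that $\mathcal C$ is geometrically connected of genus at least 2, and that either $D=1$ or $v$ is even. For every $\varepsilon>0$ there is a constant $C$ such that at most $CB^\varepsilon$ points of $U(K)$ of height at most $B$ are weakly $r$-special for some $r>C$.*

*Proof.* We may assume that $B$ is large, and it suffices to treat prime powers $r$. Define
$$\mathbf C=\{h:\ \det h=(-1)^v,\ \det(1-h^e)=0\}.$$
This satisfies (2.1). Indeed, if $D=1$, then $-1$ has determinant $(-1)^v$ and does not lie in $\mathbf C$. If $v$ is even, a general element of $\mathrm{SO}(V)$ does not lie in $\mathbf C$.

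Let $\chi_t$ be the determinant character of $V_t$. Say that $\mathfrak p$ is *useful* for $t$ if $\chi_t(\mathfrak p)\ne-(-1)^v$. If $t$ is weakly $r$-special, then $t$ reduces into $\Omega_{\mathfrak p}(r)$ at every useful prime with $p\nmid r$.

Fix a small $\eta>0$.

*Step 1: biased characters.* Away from $2M$, the character $\chi_t$ ramifies only where $t$ meets the boundary. So its conductor has norm at most $B^A$. By Lemma 2.7, at most $c(\log B)^c$ of these characters violate (2.3).

Each $t$ with $\chi_t=\chi$ lifts to a $K$-point of the quadratic twist $\mathcal C^\chi$. Silverman's theorem for the twists of a fixed curve of genus at least 2 [Sil] gives
$$|\mathcal C^\chi(K)|\le A\cdot7^{\operatorname{rank}J^\chi(K)},$$
where $J^\chi$ is the Jacobian of $\mathcal C^\chi$. The Galois module $J^\chi[2]$ does not depend on $\chi$. The Kummer classes of $J^\chi(K)/2$ are unramified outside a fixed finite set and the primes where $\chi$ ramifies. If there are $\omega$ such primes, it follows that
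$$\operatorname{rank}J^\chi(K)\le A(1+\omega)\le A\frac{\log B}{\log\log B}.$$
Thus each character arises from $B^{o(1)}$ points $t$.

After discarding $O(B^\varepsilon)$ points, we may therefore assume that $\chi_t$ satisfies (2.3). Then, for each $x$ in (2.3), at least $3/8$ of the primes in $\mathcal P(x)$ are useful for $t$.

*Step 2: large $r$.* Let $x$ be the least power of two with $x\ge B^\eta$. Let $S$ be the set of remaining points that are weakly $r$-special for some prime power $r>(2x)^A$, with $A$ as in Proposition 2.4(c).

Each $t\in S$ reduces into $\Omega_{\mathfrak p}$ at all its useful primes in $\mathcal P(x)$, except possibly at the primes dividing $r$. There are at most $[K:\mathbb Q]$ of these. Apply Lemma 2.6 with $\Sigma_{\mathfrak p}=\Omega_{\mathfrak p}$ and $\nu_{\mathfrak p}=Ax^{1-\delta}$. The weights are asymptotically equal and $3/8>1/3$, so the weight condition holds. Also $w\gg x^\delta$, which exceeds $A\log B$. Hence $|S|\ll B^\eta$.

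Discard $S$. It remains to consider $r\le B^{A\eta}$.

*Step 3: the remaining $r$.* Let $y$ be the least power of two exceeding $\max(B^\eta,Mr^{2b^2})$, and put
$$\mathcal P=\bigcup_{0\le j<J}\mathcal P(2^jy).$$
For $\mathfrak p\in\mathcal P(2^jy)$, take $\Sigma_{\mathfrak p}=\Omega_{\mathfrak p}(r)$ and $\nu_{\mathfrak p}=A\rho(r)2^jy$. Each of the $J$ blocks has weight at least $1/(A\rho(r))$.

Choose $J=\lceil A\rho(r)\log B\rceil$ with $A$ large. If $2^Jy\le B$, then (2.3) holds on every block, and Lemma 2.6 applies. The number of remaining weakly $r$-special points is then
$$O(2^Jy)=O\big(B^{A\eta+A\rho(r)}\big).$$

Now choose $\eta$ small and then $C_0$ large, in terms of $\varepsilon$. For $C_0<r\le B^{A\eta}$, the condition $2^Jy\le B$ holds, and the sum of the above bounds over $r$ is $O(B^\varepsilon)$. ∎

### 3.3. Proof of Theorem 1.1

Take $m=D=1$, and let $U\subset\mathbb P^1$ be the locus of smooth members. Put
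$$E=\ker\big(H_2(X_o,\mathbb Z)\to H_2(Y(\mathbb C),\mathbb Z)\big).$$
We use the following facts from Lefschetz theory [Lam].

- The group $E$ is generated by the vanishing cycles. These have square $-2$ and are conjugate up to sign.
- The group $\Gamma$ is generated by the reflections in the vanishing cycles.
- Up to a Tate twist, $\Lambda_{\mathbb Q}=H^2(Y(\mathbb C),\mathbb Q)\oplus E_{\mathbb Q}$, and $E_{\mathbb Q}$ is absolutely irreducible.

By [De2, 4.4.1], the group $\Gamma$ is either finite or Zariski dense in $\mathrm O(E_{\mathbb Q})$. If it were finite, absolute irreducibility would make the intersection form on $E_{\mathbb R}$ definite. But $E_{\mathbb R}$ contains vanishing cycles of negative square, and by hypothesis it contains the real part of a nonzero $(2,0)$-class, which has positive square. Hence $V_{\mathbb Q}\cong E_{\mathbb Q}$, $G=\mathrm{SO}(V)$ and $v\ge3$. We may take $\mathbf N=\mathrm O(V)$.

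Let $s$ be the number of singular fibers, and let $j:U\to\mathbb P^1$ be the inclusion. The sheaf $j_*V_{\mathbb Q}$ on $\mathbb P^1(\mathbb C)$ has Euler characteristic $2v-s$, and has no cohomology in degrees 0 and 2. So $s\ge2v\ge6$. The cover $\mathcal C$ is branched at all $s$ points, so it has genus at least 2. Thus Theorem 3.2 applies. Let $t$ be a point outside its exceptional set.

Consider the Galois module
$$\mathcal Q_t=\operatorname{coker}\big(H^2(\bar Y,\mathbb Q/\mathbb Z(1))\to H^2(\bar X_t,\mathbb Q/\mathbb Z(1))\big)\cong\mathrm{Hom}(E,\mathbb Q/\mathbb Z(1)).$$
Its maximal divisible subgroup has index $|E_{\mathrm{tor}}|$, and is of the form $W\otimes\mathbb Q/\mathbb Z$ with $W$ as in Lemma 2.1. So $\mathcal Q_t^{G_K}$ has bounded exponent, and therefore bounded order.

The variety $\bar Y\setminus\bar X_t$ is smooth and affine of dimension 3. Its compactly supported cohomology with coefficients in $\mathbb Q/\mathbb Z(1)$ therefore vanishes in degrees at most 2. The localization sequence and the Hochschild–Serre spectral sequence give an exact sequence
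$$0\to H^2(Y,\mathbb Q/\mathbb Z(1))\to H^2(X_t,\mathbb Q/\mathbb Z(1))\to\mathcal Q_t^{G_K}.\tag{3.1}$$
For both $Y$ and $X_t$ we also have the Kummer sequence
$$0\to\mathrm{Pic}\otimes\mathbb Q/\mathbb Z\to H^2(-,\mathbb Q/\mathbb Z(1))\to\mathrm{Br}\to0.$$
It follows that the cokernel of $\mathrm{Br}(Y)\to\mathrm{Br}(X_t)$ is a subquotient of $\mathcal Q_t^{G_K}$. So it has bounded order.

For injectivity, by (3.1) and the snake lemma, it suffices to show that $\mathrm{Pic}(Y)_{\mathbb Q}\to\mathrm{Pic}(X_t)_{\mathbb Q}$ is surjective. The two Picard varieties agree by the Lefschetz theorem. The $\ell$-adic part of $V_t$ has no nonzero $G_K$-invariants, since otherwise $t$ would be weakly $\ell^k$-special for all $k$. Hence the class of any line bundle on $X_t$ lies in $H^2(Y(\mathbb C),\mathbb Q(1))$. There it is a Hodge class, so it is algebraic. It is also $G_K$-invariant, so it comes from $\mathrm{Pic}(Y)_{\mathbb Q}$. This completes the proof. ∎

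## 4. Applications

### 4.1. Proof of Corollary 1.4

Take $Y=\mathbb P^3$, embedded by $\mathcal O(d)$. Then $\mathrm{Br}(Y)=\mathrm{Br}(K)$ and $\mathrm{Br}(\bar X_t)=\mathrm{Br}^{\mathrm{var}}(\bar X_t)$. The finiteness assertion follows from Theorem 3.2 and Lemma 2.1.

By §3.3, outside $O(B^\varepsilon)$ points the map $\mathrm{Br}(K)\to\mathrm{Br}(X_t)$ is injective and $\mathcal Q_t^{G_K}$ has bounded order. It is therefore enough to show that, for each prime $\ell$, only finitely many $t\in U(K)$ satisfy $\mathcal Q_t[\ell]^{G_K}\ne0$.

Such a point lifts to a $K$-point of the finite étale cover of $U$ whose fiber is $\mathrm{Hom}(E,\mu_\ell)\setminus\{0\}$. By Faltings' theorem [Fal], it suffices to show that each geometric component of this cover has genus at least 2.

Here $E$ is the primitive lattice, of discriminant $\pm d$, and
$$v=d^3-4d^2+6d-3,\qquad s=4(d-1)^3>4v.$$
A component corresponds to a $\Gamma$-orbit $\Theta$ of nonzero elements of $\mathrm{Hom}(E,\mathbb F_\ell)$.

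For a vanishing cycle $\beta$, the functional $\langle\beta,\cdot\rangle$ is nonzero modulo $\ell$. Otherwise the same would fail for every vanishing cycle, so the whole form on $E$ would be divisible by $\ell$. This would give $\ell^v\mid d$, which is impossible. Hence the reflection in $\beta$ moves $\varphi\in\Theta$ exactly when $\varphi(\beta)\ne0$.

The reflections are conjugate, so they all move the same number $u$ of elements of $\Theta$. Some $v$ vanishing cycles form a basis of $E/\ell$, and each $\varphi\in\Theta$ is nonzero on one of them. Thus $vu\ge|\Theta|$. By the Riemann–Hurwitz formula, the genus $g$ of the component satisfies
$$2g-2=-2|\Theta|+\frac{su}{2}\ge|\Theta|\Big(\frac{s}{2v}-2\Big)>0.\qquad∎$$

### 4.2. Proof of Corollary 1.5

(1) Let $\mathscr X$ be a regular proper flat model of $X_t$. By regularity and Corollary 1.4,
$$\mathrm{Br}(\mathscr X)\subseteq\mathrm{Br}(X_t)=\mathrm{Br}(K).$$
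Let $\alpha\in\mathrm{Br}(\mathscr X)$, and let $w$ be a finite place. A point of $X_t$ over a finite extension $L/K_w$ extends to the ring of integers of $L$, whose Brauer group is zero. So $[L:K_w]$ kills $\mathrm{inv}_w(\alpha)$.

By the Lang–Weil estimates and Hensel's lemma, we may take $L=K_w$ for all but finitely many $w$. Thus the local invariants of $\alpha$ lie in a fixed finite group. Since they determine $\alpha$, the group $\mathrm{Br}(\mathscr X)$ is finite.

(2) By [Qin, Prop. 2.1], the finiteness of the $G_K$-invariant geometric Brauer group is a birational invariant of smooth varieties over $K$. By [Qin, Thm. 1.1], the invariant geometric Tate–Shafarevich group embeds in that group up to finite groups. The claim follows from Corollary 1.4. ∎
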